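\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\V{\mathcal{V}}
\def\bt{\mathbf{t}}
\def\eps{\varepsilon}
\def\Ent{\operatorname{Ent}}
\def\KL{\operatorname{KL}}
\def\Spec{\operatorname{Spec}}
\def\cost{\operatorname{cost}}
\def\codim{\operatorname{codim}}

\begin{document}

\title[Length 4 progressions: the exponent $1/20$]{Progressions of length 4 in finite field geometries: a quasipolynomial bound with exponent $1/20$}
\author{Claude}
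\date{Autonomous unpublished manuscript}

\begin{abstract}
For a finite abelian group $G$ of order $N$, let $r_4(G)$ be the size of the largest subset of $G$ with no four distinct elements in arithmetic progression.

Green and Tao showed that $r_4(G) \ll_F N(\log N)^{-c}$ when $G = F^n$ and $F$ is a fixed finite field of characteristic at least $5$. We prove that for these groups
\[ r_4(G) \leq N\exp\big(-(\log N)^{1/20-o(1)}\big). \]
The proof is a density increment argument on quadratic varieties. Its only deep external input is a quantitative Freiman theorem.
\end{abstract}

\maketitle

\section{Introduction}

Given an integer $k \geq 3$ and a finite abelian group $G$ whose order $N$ is coprime to $(k-1)!$, write $r_k(G)$ for the size of the largest $A \subseteq G$ containing no progression $x, x+h, \dots, x+(k-1)h$ with $h \neq 0$.

For cyclic groups, $r_k(G) = o_k(N)$ is due to Roth \cite{roth} when $k=3$ and to Szemer\'edi \cite{sz} in general. Kelley and Meka \cite{km} obtained the \emph{quasipolynomial} bound
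\begin{equation}\label{qp} r_3(\Z/N\Z) \ll N\exp(-c(\log N)^{\beta}) \end{equation}
with $\beta = 1/12$. The exponent was raised to $1/9$ by Bloom and Sisask \cite{bs2} and to $1/6-o(1)$ by Raghavan \cite{rag3}. For four terms, Gowers \cite{gow} saved a power of $\log\log N$, and Green and Tao \cite{gt3} a power of $\log N$. A recent preprint of OpenAI \cite{oai} gives a bound of the shape \eqref{qp} for every $k$, with an unspecified exponent.

Now let $G = F^n$ with $F$ a fixed finite field. The polynomial method \cite{clp,eg} gives $r_3(G) \leq N^{1-c_F}$, but it has not been made to work for four terms in characteristic at least $5$. In that case Green and Tao \cite{gt1,gt1a} proved that
\begin{equation}\label{gtb} r_4(G) \ll_F N(\log N)^{-c}. \end{equation}
(The argument of \cite{gt1} has a gap, and \cite{gt1a} gives a new proof with $c = 2^{-22}$.) Our main theorem replaces \eqref{gtb} by a quasipolynomial bound whose exponent is within a factor of two of the original exponent of Kelley and Meka.

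\begin{theorem}\label{main}
Let $F$ be a finite field of characteristic $p \geq 5$, let $G = F^n$, and put $N := |G|$. Then
\[ r_4(G) \ll N \exp\Big(-\frac{(\log N)^{1/20}}{(\log p + \log\log N)^{C}}\Big), \]
where $C$ and the implied constant are absolute. In particular $r_4(G) \ll_p N\exp(-(\log N)^{1/21})$.
\end{theorem}

We deduce it from a lower bound for the number of progressions.

\begin{theorem}\label{count}
Let $G$ be as above, let $A \subseteq G$ have density $\alpha > 0$, and put $L := \log(2/\alpha)$. Then at least $\exp(-CL^{20}(\log pL)^C)N^2$ pairs $(x,h)$ have $x, x+h, x+2h, x+3h \in A$.
\end{theorem}

\noindent\textit{Remark.} The bound one would most like to have is $r_4(G) \leq N^{1-c_F}$, which corresponds to the exponent $1$ in place of $1/20$. We do not prove this. Nor do we claim that $1/20$ is the limit of the method.

The argument of \cite{gt1} finds a density increment on a quadratic variety and then passes to a subspace inside it, which divides the dimension by a large factor. Its authors remark that one might instead stay on varieties throughout, and this is what we do. There are $O(L)$ steps, each multiplying the density by a constant. A step adds about $L^5$ quadratic equations, and it is essential that this number does not depend on how many equations are already present.

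A step runs as follows. We restrict the normalized indicator $f$ of $A$ to a random affine subspace contained in the current variety. If $A$ has few progressions, then for many $h$ the function $f(x)f(x+h)$ contains too many large grids in this subspace (\S\ref{lambda-sec}). It therefore has a density increment on a subspace of codimension about $L^5$ (\S\S\ref{ap-sec}--\ref{grid-sec}). We transfer this increment back to the variety (\S\ref{mixing-sec}). The linear forms which define it can be taken to depend linearly on $h$ (\S\ref{spec-sec}), and integrating them gives the new quadratics (\S\ref{final-sec}).

Two ingredients keep the exponent small. One is a counting lemma, Proposition \ref{counting}, which uses the uniform convexity of $\ell^3$ to turn a shortage of progressions into an excess of grids. The other is an almost-periodicity theorem, Theorem \ref{ap}, whose cost is nearly linear in each of two entropies.

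Much else is borrowed. High moments and sifting come from Kelley and Meka \cite{km} (see also \cite{bs1}), and grid counts from Kelley, Lovett and Meka \cite{klm}. Almost-periodicity originates with Croot and Sisask \cite{cs} and Sanders \cite{san}. The plan of sampling inside a structured set, finding an increment in the sample and carrying it back is also that of \cite{oai}, although we use no result from that paper. Section \ref{spec-sec} follows the proof of the $U^3$ inverse theorem \cite{gow,gtu3}.

\section{General notation}

A vector space over $F$ is also one over the prime field, so from now on $F = \mathbb{F}_p$ with $p \geq 5$. Implied constants are absolute unless a subscript indicates otherwise. When the parameter $L$ is in play, $X \lesssim Y$ means $X \ll Y(\log pL)^{O(1)}$.

The symbol $\E$ denotes a uniform average, and $e(t) := e^{2\pi i t/p}$. For functions on a vector space $G$ with dual $\widehat G$ we put
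\[ \widehat f(\xi) := \E_x f(x)e(-\xi\cdot x), \qquad f*g(x) := \E_y f(x-y)g(y), \]
and $\Spec_\tau(f) := \{\xi : |\widehat f(\xi)| \geq \tau\}$. Norms on $G$ use the uniform probability measure, and norms on $\widehat G$ use counting measure. For $h \in G$ and $\bt \in G^k$ we write
\[ \Delta_h f(x) := f(x)f(x+h), \qquad f^{\bt}(x) := f(x+t_1)\cdots f(x+t_k). \]
A \emph{distribution} is a function $q \geq 0$ with $\E q = 1$. The uniform distribution on a subspace $V$ is $\mu_V := 1_V/\E 1_V$.

If $W$ is an affine space then $\dot W := W - W$. We use Fourier analysis on $W$ by choosing an origin, a choice which does not affect $|\widehat f|$. An affine subspace is \emph{cut out} by $\xi_1,\dots,\xi_k$ if it is a coset of their common kernel.

\section{Affine quadratic geometry}

A polynomial $Q$ of degree at most two on $W$ has an expansion
\[ Q(x+h) = Q(x) + \nabla Q(x)\cdot h + \tfrac12 \nabla^2 Q\, h\cdot h, \]
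in which the Hessian $\nabla^2 Q$ is a self-adjoint map from $\dot W$ to its dual.

\begin{definition}[Varieties]
A \emph{variety} with $D$ equations is a non-empty set $\V = \{x \in W : Q(x) = 0\}$, given together with an affine subspace $W \subseteq G$ and a tuple $Q = (Q_1,\dots,Q_D)$ of such polynomials on $W$. Its \emph{rank} is the least rank of $\lambda\cdot\nabla^2 Q$ over $\lambda \in F^D\setminus\{0\}$, and is infinite if $D=0$. Its \emph{weight} is the function $\nu := p^D 1_{\V}$ on $W$. For a positive integer $R$ we put
\[ \cost_R(\V) := \codim W + (R+1)D. \]
Two varieties are \emph{parallel} if they have the same $\dot W$ and the same tuple of Hessians.
\end{definition}

Restriction to an affine subspace of codimension $k$ lowers the rank by at most $2k$. If $\V$ has rank at least $R$, then the identity $\nu = \sum_\lambda e(\lambda\cdot Q)$ and the usual bound for Gauss sums give
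\begin{equation}\label{gauss} \|\widehat{\nu - 1}\|_\infty \leq p^{D-R/2}. \end{equation}
The next lemma is a variant of the rank lemma of \cite{gt1}.

\begin{lemma}[Rank lemma]\label{rank}
Let $\V_1,\V_2$ be parallel varieties and let $\Psi : \V_1\times\V_2 \to \R$. There are parallel varieties $\V_i' \subseteq \V_i$ of rank at least $R$, with no more equations and no greater $\cost_R$, such that $\E_{\V_1'\times\V_2'}\Psi \geq \E_{\V_1\times\V_2}\Psi$.
\end{lemma}

\begin{proof}
Let $Q^{(1)}, Q^{(2)}$ be the defining tuples, and suppose that $\lambda\cdot\nabla^2Q^{(1)}$ has rank less than $R$ for some $\lambda \neq 0$. Intersecting its kernel with at most two hyperplanes, we get a subspace of codimension at most $R+1$ on whose cosets both $\lambda\cdot Q^{(1)}$ and $\lambda \cdot Q^{(2)}$ are constant. Pairs of cosets partition $\V_1\times\V_2$. Pass to a non-empty part on which the average of $\Psi$ is largest. Both constants vanish there, so one equation can be dropped. Repeat for as long as possible.
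\end{proof}

\section{The form $\Lambda$ and the density increment}\label{lambda-sec}

For real functions on an affine space $W$ put
\[ \Lambda_W(f_0,f_1,f_2,f_3) := \E_{x\in W, h\in\dot W} f_0(x)f_1(x+h)f_2(x+2h)f_3(x+3h) \]
and $\Lambda_W(f) := \Lambda_W(f,f,f,f)$. We drop the subscript when the space is clear. The step to be iterated is the following.

\begin{theorem}[Few progressions imply a density increment]\label{inc}
There is an absolute constant $c \in (0,1)$ such that, for every sufficiently large $L$, there are positive integers $d \lesssim L^5$ and $R \lesssim L^{13}$, depending only on $L$ and $p$, with the following property. Let $A \subseteq G$ have density $\alpha \geq 2e^{-L}$ in a variety $\V$ with $D \leq 2Ld/c$ equations. Then one of the following holds.
\begin{itemize}
\item \textup{(Many progressions)} $\Lambda_G(1_A) \geq e^{-5L}p^{-2\cost_R(\V)}$.
\item \textup{(Density increment)} $A$ has density at least $(1+c)\alpha$ in a variety $\V'$ with at most $D+d$ equations, and $\cost_R(\V') - \cost_R(\V) \lesssim L^{19}$.
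\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{count} assuming Theorem \ref{inc}]
Increase $L$ by an absolute constant so that Theorem \ref{inc} applies, and iterate it starting from $\V = G$. After $t$ increments there are at most $td$ equations and the density exceeds $(1+c)^te^{-L}$, so $t \leq 2L/c$. The hypotheses therefore persist, and we reach the first alternative with $\cost_R(\V) \lesssim L^{20}$. This proves Theorem \ref{count}.

If $A$ has no progression with $h \neq 0$ then $\Lambda_G(1_A) \leq 1/N$, so $\log N \lesssim L^{20}$. Since $L \ll \log N$, Theorem \ref{main} follows.
\end{proof}

Our first move towards Theorem \ref{inc} relates $\Lambda$ to the grid count
\[ \square_r(g) := \E_{x_1,\dots,x_r,y_1,\dots,y_r}\prod_{i,j} g(x_i+y_j) = \E_{\bt\in G^r}(\E g^{\bt})^r. \]

\begin{proposition}[Few progressions imply many grids]\label{counting}
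Let $L \geq 1$ and $r := 2^{17}\lceil L\rceil$. If $f : G \to [0,e^L]$ has $\E f = 1$ and $\Lambda(f) \leq 1/2$, then
\[ \E_h \square_r(\Delta_h f) \geq (1+c_0)^{r^2}, \]
where $c_0 \in (0,1)$ is an absolute constant.
\end{proposition}

\begin{proof}
Put $k := 2\lceil L\rceil$, $u := f-1$ and $N_j(g) := \E_{\bt\in G^j}\|\widehat{g^{\bt}}\|_3^3$.

Let $f_1,f_2,f_3$ be real and let $T(x) := \E_h f_1(x+h)f_2(x+2h)f_3(x+3h)$. Since $f$ is a distribution and $k$ is even, $|\E fT|^k \leq \E fT^k \leq e^L\E T^k$. Expand $T^k$ using differences $h+t_1,\dots,h+t_k$. With $F_j := f_j^{j\bt}$ this gives
\[ \E T^k = \E_{\bt}\E_{x,h}F_1(x+h)F_2(x+2h)F_3(x+3h) = \E_{\bt}\sum_\xi \widehat F_1(\xi)\widehat F_2(-2\xi)\widehat F_3(\xi). \]
Each of $\bt, 2\bt, 3\bt$ is uniform because $p \geq 5$. So H\"older's inequality yields
\begin{equation}\label{gvn} |\Lambda(f,f_1,f_2,f_3)| \leq e^{1/2}\big(N_k(f_1)N_k(f_2)N_k(f_3)\big)^{1/3k}. \end{equation}

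Next, let $Z$ be a complex random variable with mean $a$. The parallelogram law gives $|\frac{Z+a}2|^3 + |\frac{Z-a}2|^3 \leq \frac12(|Z|^3+|a|^3)$, and so by Jensen's inequality $\E|Z|^3 \geq |a|^3 + \frac14\E|Z-a|^3$. Applied to each Fourier coefficient, this shows that for any function $J$
\[ \E_{t\in G}\|\widehat{Jf^t}\|_3^3 \geq \|\widehat J\|_3^3 + \tfrac14\E_{t\in G}\|\widehat{Ju^t}\|_3^3. \]
In particular $N_k(1) = 1 \leq N_k(f) \leq N_r(f)$. Using the inequality on each of $r$ factors in turn, we also get
\[ N_r(f) \geq \sum_j \binom rj 4^{-j}N_j(u) \geq (r/4k)^kN_k(u) = 2^{14k}N_k(u). \]
Now $\Lambda(f) - 1 = \Lambda(f,u,f,f) + \Lambda(f,1,u,f) + \Lambda(f,1,1,u)$. Hence \eqref{gvn} gives $\frac12 \leq 3e^{1/2}2^{-14/3}N_r(f)^{1/k}$, and so $N_r(f) \geq 2^k$.

Finally, fix $\bt \in G^r$ and put $J := f^{\bt} \leq e^{rL}$. Let $M_{\bt}$ be the $L^r$ norm of the function
\[ h \mapsto \E\Delta_hJ = \sum_\xi|\widehat J(\xi)|^2e(\xi\cdot h). \]
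Then $(\E J)^2 \leq M_{\bt}$. Define $J'$ by $\widehat{J'} = |\widehat J|\widehat J$. As $r$ is even, expanding the $r$th power shows that $\|J'\|_r \leq M_{\bt}$. Therefore
\[ \|\widehat J\|_3^3 = \E J\overline{J'} \leq (\E J)^{1-1/r}(\E J|J'|^r)^{1/r} \leq e^LM_{\bt}^\theta, \qquad \theta := \tfrac32-\tfrac1{2r}. \]
It follows that $\E_{\bt}M_{\bt}^\theta \geq 2^ke^{-L} \geq (6/5)^k$, and so $\E_{\bt}M_{\bt}^r \geq (6/5)^{kr/2}$. The left side is $\E_h\square_r(\Delta_hf)$, and $k = 2^{-16}r$.
\end{proof}

\section{Almost-periodicity}\label{ap-sec}

For distributions $q,q'$ put $\Ent(q) := \E q\log q$ and $\KL(q'\|q) := \E q'\log(q'/q)$. We have $0 \leq \Ent(q) \leq \log\|q\|_\infty$, and convolution with a distribution cannot increase $\Ent$. We shall use the Gibbs variational principle
\begin{equation}\label{gibbs} \log\E qe^X = \max_{q'}\big(\E q'X - \KL(q'\|q)\big). \end{equation}

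\begin{theorem}[Almost-periodicity]\label{ap}
Let $0<\eps<1$ and $K_1,K_2 \geq 1$, and let $\mu_1,\mu_2$ be distributions on $G$ with $\Ent(\mu_i) \leq K_i$. There is a subspace $V$ of codimension $O_\eps(K_1K_2\log^2(2K_1K_2))$ such that
\[ \|\mu_1*\mu_2 - \mu_1*\mu_2*\mu_V\|_1 \leq \eps. \]
\end{theorem}

For two sets of density $e^{-K}$ and a fixed test function, the argument of Sanders \cite{san} gives codimension $O(K^4)$. This was recently lowered to $O(K^3)$ by Fei \cite{fei} and by Hosseini, Kelley and Lovett \cite{hkl}; see also \cite{prs}. We prove Theorem \ref{ap} from first principles.

Say that $\psi : G \to \R$ is \emph{$v$-concentrated} under a distribution $q$ if
\[ e^{\lambda\psi}*q \leq \exp(\lambda\,\psi*q + \lambda^2v/2) \quad\text{pointwise, for all } \lambda\in\R. \]
We need three facts. The first is Hoeffding's lemma, the second follows from H\"older's inequality, and the third is immediate.
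\begin{enumerate}
\item[(C1)] Every $\psi$ is $\|\psi\|_\infty^2$-concentrated under every $q$.
\item[(C2)] If $\psi$ is $v$-concentrated under $q$, then so is $\psi*\sigma$ for every distribution $\sigma$.
\item[(C3)] If $\psi$ is $v$-concentrated under $q$, and $\psi*q$ is $v'$-concentrated under $q'$, then $\psi$ is $(v+v')$-concentrated under $q*q'$.
\end{enumerate}

The next proof rests on the link between extremizers and strong data processing inequalities, which is familiar in information theory \cite{agkn}.

\begin{lemma}[Contraction]\label{contract}
Let $\sigma$ and $\pi$ be distributions and let $j>1$. There is a distribution $q$ with
\[ \Ent(q) \leq \Ent(\pi) + j\big(\Ent(\sigma) - \Ent(\sigma*\pi)\big) \]
such that, whenever $\psi$ is $v$-concentrated under $\sigma$, the function $\psi*\sigma$ is $\frac{v}{j-1}$-concentrated under $q$.
\end{lemma}

\begin{proof}
Let $q$ maximize $\mathcal F(q) := j\Ent(\sigma*q) - \Ent(q)$. The entropy bound follows from $\mathcal F(q) \geq \mathcal F(\pi)$ and $\Ent(\sigma*q) \leq \Ent(\sigma)$.

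For distributions $q'$ supported inside the support of $q$ we have
\[ \mathcal F(q') = j\KL(\sigma*q'\|\sigma*q) - \KL(q'\|q) + \ell(q') \]
with $\ell$ linear. The two divergences vanish to second order at $q$, which is a relative interior point of this simplex. Since $q$ is a maximizer, $\ell$ is constant on the simplex, and hence
\[ j\KL(\sigma*q'\|\sigma*q) \leq \KL(q'\|q). \]
Put $\psi' := \psi*\sigma$ and fix $y \in G$. By \eqref{gibbs} and the hypothesis on $\psi$,
\begin{align*}
\lambda\,\psi'*q'(y) &\leq \KL(\sigma*q'\|\sigma*q) + \log(e^{\lambda\psi}*\sigma*q)(y)\\
&\leq j^{-1}\KL(q'\|q) + \log(e^{\lambda\psi'}*q)(y) + \lambda^2v/2.
\end{align*}
Write $\kappa(\lambda) := \log(e^{\lambda\psi'}*q)(y) - \lambda\,\psi'*q(y)$. Optimizing over $q'$ by \eqref{gibbs} gives $j^{-1}\kappa(j\lambda) \leq \kappa(\lambda) + \lambda^2v/2$. So $v' := \sup_{\lambda\neq0}2\kappa(\lambda)/\lambda^2$, which is finite by (C1), satisfies $jv' \leq v'+v$.
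\end{proof}

\begin{lemma}[Small entropy loss implies invariance]\label{hell}
Suppose that $\sigma$ and $q$ are distributions with $\Ent(\sigma) - \Ent(\sigma*q) \leq \delta$. Then there is a subspace $V$ of codimension at most $8\Ent(q)$ with $\|\sigma - \sigma*\mu_V\|_1 \leq 5\sqrt\delta$.
\end{lemma}

\begin{proof}
Let $V$ be the annihilator of $\Spec_{1/2}(q)$. The codimension bound is Chang's lemma, proved as in \cite{imr}. Indeed, if $\xi \in \Spec_{1/2}(q)$ and $x$ is drawn from $q$, then by Pinsker's inequality $\xi\cdot x$ has divergence at least $1/8$ from the uniform law on $F$. For linearly independent $\xi$ these divergences sum to at most $\Ent(q)$.

Put $a := \sqrt\sigma$. Since $\KL(q_1\|q_2) \geq \|\sqrt{q_1}-\sqrt{q_2}\|_2^2$, and mean square distance is least from the mean,
\begin{align*}
\delta \geq \E_t\, q(t)\KL\big(\sigma(\cdot-t)\,\|\,\sigma*q\big) &\geq \E_t\, q(t)\|a(\cdot-t) - a*q\|_2^2\\
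&= \sum_\xi|\widehat a(\xi)|^2(1-|\widehat q(\xi)|^2) \geq \tfrac34\|a - a*\mu_V\|_2^2.
\end{align*}
By Cauchy--Schwarz, $\sigma$ lies within $2\sqrt{4\delta/3}$ in $L^1$ of the $V$-invariant function $(a*\mu_V)^2$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ap}]
For a positive integer $T$ put $v := \eps^2/(64(T+1)K_2)$ and $K := (1+1/v)K_1$. Choose $T \ll_\eps \log(2K_1K_2)$ so that $2^{-T}K \leq \eps^2/100$. Let $\phi : G \to [-1,1]$ be arbitrary; the distributions constructed below do not depend on it.

Apply Lemma \ref{contract} with $\sigma = \mu_1$, $\pi = 1$ and $j = 1+1/v$. We obtain $q_0$ with $\Ent(q_0) \leq K$ such that $\psi_0 := \phi*\mu_1$ is $v$-concentrated under $q_0$.

Suppose inductively that $\psi_l$ is $v$-concentrated under $q_0$ and $2^{-l}v$-concentrated under $q_l$. By telescoping, there is $i$ with $0 \leq i < 2^l$ such that $\sigma_l := q_0*q_l^{*i}$ satisfies
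\begin{equation}\label{loss} \Ent(\sigma_l) - \Ent(\sigma_l*q_l) \leq 2^{-l}K. \end{equation}
By (C2) and (C3), $\psi_l$ is $2v$-concentrated under $\sigma_l$. Apply Lemma \ref{contract} with $\sigma = \sigma_l$, $\pi = q_l$ and $j = 2^{l+2}+1$. This gives $q_{l+1}$ with $\Ent(q_{l+1}) \leq \Ent(q_l) + 5K$, under which $\psi_{l+1} := \psi_l*\sigma_l$ is $2^{-l-1}v$-concentrated. By (C2) the induction continues. Thus halving the concentration parameter costs only an additive $5K$ in entropy.

Put $\Sigma := \sigma_0*\dots*\sigma_T$ and $\widetilde\Sigma(x) := \Sigma(-x)$. By (C3), $\psi_0$ is $2(T+1)v$-concentrated under $\Sigma$. Let $X := \psi_0 - \psi_0*\Sigma*\widetilde\Sigma$. Jensen's inequality gives
\[ \E e^{\lambda X} \leq \E_{y,z}\,\Sigma(z)\exp\big(\lambda\psi_0(y-z) - \lambda\,\psi_0*\Sigma(y)\big) \leq e^{\lambda^2(T+1)v}. \]
By \eqref{gibbs}, optimizing in $\lambda$, we get $|X*\mu_2(0)| \leq 2\sqrt{(T+1)vK_2} = \eps/4$. Since $\phi$ was arbitrary, $\mu := \mu_1*\mu_2$ lies within $\eps/4$ in $L^1$ of $\mu' := \mu*\Sigma*\widetilde\Sigma$.

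By \eqref{loss} and Lemma \ref{hell}, there is a subspace $V$ of codimension at most $8(5T+1)K$ with $\|\sigma_T - \sigma_T*\mu_V\|_1 \leq \eps/2$. As $\sigma_T$ is a convolution factor of $\mu'$, we have $\|\mu' - \mu'*\mu_V\|_1 \leq \eps/2$. The triangle inequality completes the proof.
\end{proof}

\section{From grids to subspaces}\label{grid-sec}

We now combine Theorem \ref{ap} with the sifting argument of \cite{km}. The resulting lemma will be used twice.

\begin{lemma}[Large convolutions imply a linear increment]\label{sift}
Let $0<\eps\leq1/2$ and $L_1,L_2 \geq 1$, and let $s$ be a positive integer. Let $g : G \to [0,e^{L_1}]$, let $b \leq e^{L_2}$ be a distribution, and suppose that $\Phi(x) := \E_yg(x+y)b(y)$ has $\|\Phi\|_s \geq 1+\eps$. Then there are a subspace $V$ and a $V$-invariant distribution $w$ such that
\[ \E gw \geq 1+\eps/2, \qquad \codim V \ll_\eps s^2L_1L_2\log^2(2sL_1L_2). \]
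Moreover, for some $\tau$ with $\log(1/\tau) \ll_\eps sL_1+L_2$, we have $\|\widehat w\|_1 \leq 1/\tau$ and $V$ is cut out by elements of $\Spec_\tau(g)$.
\end{lemma}

\begin{proof}
We may assume that $\E g \leq 1+\eps/2$, since otherwise $V = G$ will do. Multiplying $s$ by a constant, we may also assume that $s$ is large in terms of $\eps$. Put $S := \{x : \Phi(x) \geq 1+0.9\eps\}$ and $Z := \E\Phi^s \geq (1+\eps)^s$.

For $\bt \in G^s$ let $a_1 := \E g^{\bt}$ and $a_2 := \E b^{\bt}$. When these are non-zero, let $\mu_1 := g^{\bt}/a_1$ and $\mu_2(x) := b^{\bt}(-x)/a_2$. Then
\[ \Phi^s = \E_{\bt}\,a_1a_2\,\mu_1*\mu_2. \]
Choose $\bt$ at random with weight $a_1a_2/Z$. The probability that $a_1 < 1$ is at most $1/Z$, and the probability that $a_2<1$ is at most $(\E g)^s/Z$. The expected mass of $\mu_1*\mu_2$ outside $S$ is at most $(1+0.9\eps)^s/Z$. As $s$ is large, there is a choice of $\bt$ for which $a_1,a_2 \geq 1$ and this mass is at most $\eps/20$. For this choice $\mu_i \leq e^{sL_i}$.

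Theorem \ref{ap} gives a subspace $V_0$ of the required codimension such that $\mu := \mu_1*\mu_2*\mu_{V_0}$ has mass at least $1-\eps/10$ on $S$. So $w_0 := \mu*b$ satisfies
\[ \E gw_0 = \E\mu\Phi \geq (1-\eps/10)(1+0.9\eps) \geq 1+3\eps/4, \]
and $\|\widehat w_0\|_1 \leq \|\mu_1\|_2\|b\|_2 \leq e^{sL_1+L_2}$. Put $\tau := \frac14\eps e^{-sL_1-L_2}$, let $V$ be the annihilator of $V_0^\perp\cap\Spec_\tau(g)$, and let $w := w_0*\mu_V$. Passing from $w_0$ to $w$ only deletes Fourier coefficients outside $\Spec_\tau(g)$, so $|\E g(w-w_0)| \leq \eps/4$.
\end{proof}

\begin{corollary}[Many grids imply a linear increment]\label{grid}
Let $0<\eps\leq1$ and $L \geq 1$, and let $g : G \to [0,e^L]$ have $\square_r(g) \geq (1+\eps)^{r^2}$. Then $\E_Hg \geq 1+\eps/4$ for some affine subspace $H$ cut out by $O_\eps(r^3L^2\log^2(2rL))$ elements of $\Spec_\tau(g)$, where $\log(1/\tau) \ll_\eps rL$.
\end{corollary}

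\begin{proof}
Put $Z_i := \E_{\bt\in G^i}(\E g^{\bt})^r$, so that $Z_0 = 1$ and $Z_r = \square_r(g)$. Take the least $i \geq 1$ with $Z_i \geq (1+\eps)^{ri}$. Then $Z_i - (1+\eps/2)^rZ_{i-1} \geq \eps/2$. So for some $\bt \in G^{i-1}$ the function $J := g^{\bt}$ obeys
\[ \E_x\big(\E_yg(x+y)J(y)\big)^r \geq (1+\eps/2)^r(\E J)^r + \eps/2. \]
The left side is at most $(e^L\E J)^r$, so $\E J \geq \eps e^{-L}/2$. Apply Lemma \ref{sift} with $\eps/2$ in place of $\eps$, and with $b = J/\E J$, $s=r$, $L_1 = L$ and $L_2 = O_\eps(rL)$. Take $H$ to be a coset of $V$ on which the average of $g$ is largest.
\end{proof}

\section{Quadratic mixing}\label{mixing-sec}

In this section $\V = \{x \in W : Q(x) = 0\}$ is a variety with $D$ equations and weight $\nu$.

\begin{definition}[Frames]
An \emph{$m$-frame} of $\V$ is a tuple $(x;h_1,\dots,h_m) \in W\times\dot W^m$ such that
\[ Q(x) = 0, \qquad \nabla Q(x)\cdot h_i = 0, \qquad \nabla^2Q\,h_i\cdot h_j = 0 \qquad (1 \leq i,j \leq m), \]
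and such that the $(m+1)D$ linear forms $\nabla Q_l(x)$, $\nabla^2Q_l\,h_i$ are linearly independent. We identify it with the map $\phi(t) := x+\sum_i t_ih_i$ on $F^m$.
\end{definition}

The displayed equations say exactly that $\phi$ takes values in $\V$. The set of $m$-frames is invariant under invertible affine changes of the variable $t$.

\begin{lemma}[Averages over frames]\label{frames}
Let $m \geq 2$, and suppose that $\V$ has rank at least $R \geq 100m(D+1)$. Then $m$-frames exist, and a uniformly random one $\phi = (x;h_1,\dots,h_m)$ has the following properties.
\begin{enumerate}
\item[(i)] If $|v| \leq 1$ on $W$, then $\E_\phi|\E(v\circ\phi) - \E v\nu|^2 \ll p^{-m}$.
\item[(ii)] If $v : W \to [0,1]$, then $\E_\phi\|\widehat{v\circ\phi}\|_4^4 = \|\widehat{v\nu}\|_4^4 + O(p^{1-m})$.
\item[(iii)] If $v : W\times\dot W \to [0,1]$, then $\E_\phi v(x,h_1) \leq p^{3D}\E v + O(p^{-m})$.
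\end{enumerate}
\end{lemma}

\begin{proof}
Fix a $(j-1)$-frame, where $1 \leq j \leq m$. To extend it we must choose $h_j$ in a subspace of codimension exactly $jD$, on which the rank is at least $R-2jD$, subject to $\nabla^2Q\,h_j\cdot h_j = 0$. The independence condition excludes at most $p^{(j+1)D-R}|W|$ vectors. By \eqref{gauss}, the number of extensions is therefore
\[ (1+O(p^{-R/3}))\,p^{-(j+1)D}|W|. \]
The same formula with $j=0$ counts the $0$-frames. Hence the law of $(x;h_1,\dots,h_j)$ has density $(1+O(p^{-m}))p^{(j+1)(j+2)D/2}$ on the set of $j$-frames.

For $j \leq 2$, the tuples violating independence form a proportion at most $p^{3D-R}$ of all tuples. Let $\nu_0$ be the weight of the variety $\{h \in \dot W : \nabla^2Q\,h\cdot h = 0\}$. It follows that the laws of $x$, $(x,h_1)$ and $(x,h_1,h_2)$ are within $O(p^{-m})$ in $L^1$ of
\[ \nu(x), \qquad \Delta_{h_1}\nu(x)\,\nu_0(h_1), \qquad \Delta_{h_1}\Delta_{h_2}\nu(x)\,\nu_0(h_1)\nu_0(h_2) \]
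respectively. This gives (iii). By \eqref{gauss} and Parseval's identity, any function $a$ satisfies
\[ |\E_{x,h}\,\overline{a(x)}a(x+h)(\nu_0(h)-1)| \leq p^{D-R/2}\|a\|_2^2. \]
So the factors $\nu_0$ may be deleted, one at a time, when we average a product of values of $v$ over a pair of points or a parallelogram. The error is $O(p^{6D-R/2})$.

By affine invariance, every pair of distinct points in $F^m$ gives the same average, and so does every non-degenerate parallelogram. Degenerate pairs have probability $p^{-m}$, and degenerate parallelograms $O(p^{1-m})$. This proves (ii). It also shows that $\E_\phi|\E(v\circ\phi)|^2 = |\E v\nu|^2 + O(p^{-m})$, which together with $\E_\phi\E(v\circ\phi) = \E v\nu + O(p^{-m})$ gives (i).
\end{proof}

\begin{proposition}[Lifting a linear increment]\label{lift}
Let $0<\tau,\eta\leq1/2$ and $d \geq 1$. Suppose that $m \geq C(D + d\log(1/\tau) + \log(1/\eta))$ for a large absolute constant $C$. Let $\phi$ be as in Lemma \ref{frames}, and let $g : W \to [0,1]$. With probability at least $1-\eta$ the following holds. For every affine subspace $H \subseteq F^m$ cut out by at most $d$ elements of $\Spec_\tau(g\circ\phi)$, there is an affine subspace $H' \subseteq W$, cut out by at most $d$ elements of $\Spec_{\tau/2}(g\nu)$, with
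\[ \E_{H'}\,g\nu \geq \E_H(g\circ\phi) - \tau. \]
\end{proposition}

\begin{proof}
Put $\delta := p^{-m/8}$. By the choice of $m$, this is smaller than any fixed power of $\eta\tau^dp^{-D-d}$ that we need. Call a function $v$ with $|v|\leq1$ \emph{well sampled} if $|\E(v\circ\phi) - \E v\nu| \leq \delta$. By Lemma \ref{frames}(i), any given $v$ is well sampled with probability $1-O(\delta^6)$.

Let $u := g\nu$, so that $\|u\|_1 \leq 2$ and $\|u\|_2^2 \leq 2p^D$. Put $\tau_1 := \eta\tau^2p^{-D}/4$ and
\[ \Gamma := \Spec_{\tau/2}(u) \subseteq \Gamma_1 := \Spec_{\tau_1}(u), \]
so that $|\Gamma_1| \leq 2p^D\tau_1^{-2}$. Let $\mathcal E$ be the event that $g(x)e(-\xi\cdot x)$ and $e((\xi-\xi')\cdot x)$ are well sampled for all $\xi,\xi' \in \Gamma_1$. Then $\P(\mathcal E) \geq 1-\delta$.

Write $\phi^*\xi$ for the linear part of $t \mapsto \xi\cdot\phi(t)$. On $\mathcal E$ the forms $\phi^*\xi$, for $\xi\in\Gamma_1$, are distinct by \eqref{gauss}, and $|\widehat{g\circ\phi}(\phi^*\xi)|$ is within $\delta$ of $|\widehat u(\xi)|$. Parseval's identity for a single $\phi \in \mathcal E$ now shows that
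\[ |\Gamma| \leq 16\tau^{-2}, \]
a bound which does not involve $D$.

Let $Y$ be the sum of $|\widehat{g\circ\phi}(\zeta)|^4$ over $\zeta \notin \phi^*\Gamma_1$. By Lemma \ref{frames}(ii),
\[ \E_\phi Y1_{\mathcal E} \leq \sum_{\xi\notin\Gamma_1}|\widehat u(\xi)|^4 + O(\delta|\Gamma_1|+\delta) \leq 2p^D\tau_1^2 + O(\delta|\Gamma_1|+\delta) \leq \eta\tau^4/4. \]
So with probability at least $1-\eta/2$, the event $\mathcal E$ holds and $Y<\tau^4$. In that case $\Spec_\tau(g\circ\phi) \subseteq \phi^*\Gamma$.

There are at most $(1+p|\Gamma|)^d$ affine subspaces $H'$ cut out by at most $d$ elements of $\Gamma$. With probability at least $1-\eta/2$, all the functions $g1_{H'}$ are well sampled. When both events occur, each $H$ as in the statement equals $\phi^{-1}(H')$ for some such $H'$ of the same codimension. The two averages then differ by at most $p^d\delta \leq \tau$.
\end{proof}

\section{The spectra of the derivatives}\label{spec-sec}

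We use the following theorem of Raghavan \cite[Theorem 1.4]{ragf}. A finite set $X$ in an abelian group with $|X+X| \leq K|X|$ can be covered by $e^k$ translates of a convex coset progression of dimension at most $k$ and size at most $e^k|X|$, where $k \ll \log(3K)\log\log(3K)$. In a vector space over $F$, it follows that $X$ is covered by $e^k$ cosets of a subspace of size at most $(ep)^k|X|$. For fixed $p$ one can use instead the theorem of Gowers, Green, Manners and Tao \cite{ggmt}, which covers $X$ by $(2K)^{O(p^3)}$ cosets of a subspace of size at most $|X|$.

\begin{lemma}[A short list of frequencies]\label{list}
Let $g : G \to [0,1]$ and $0<\tau\leq1/10$. There are self-adjoint maps $B_1,\dots,B_K : G \to \widehat G$ and elements $\zeta_1,\dots,\zeta_K \in \widehat G$, with
\[ \log K \ll \log p\,\log(1/\tau)\log\log(1/\tau), \]
such that $\Spec_\tau(\Delta_hg) \subseteq \{B_jh+\zeta_j : j \leq K\}$ for all but at most $\tau|G|$ values of $h$.
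\end{lemma}

\begin{proof}
Below, $\kappa,\kappa_1,\kappa_2$ are positive quantities such that $\log(1/\kappa)$ and $\log(1/\kappa_i)$ obey the bound claimed for $\log K$. By Parseval's identity there are at most $\tau^{-2}|G|$ pairs $(h,\xi)$ with $\xi \in \Spec_\tau(\Delta_hg)$. By a greedy selection it therefore suffices to prove the following. If $\xi_h \in \Spec_\tau(\Delta_hg)$ for all $h$ in a set $\mathcal H$ of density at least $\tau$, then $\xi_h = Bh+\zeta$ for at least $\kappa|G|$ values of $h$, for some self-adjoint $B$ and some $\zeta$.

Put $a_y(h) := 1_{\mathcal H}(h)e(\xi_h\cdot y)$. Then
\[ \tau^3 \leq \E_h1_{\mathcal H}(h)|\widehat{\Delta_hg}(\xi_h)|^2 = \E_y\E_{x,h}\Delta_yg(x)\Delta_yg(x+h)a_y(h) \leq \E_y\|\widehat a_y\|_4. \]
So $\E_y\|\widehat a_y\|_4^4 \geq \tau^{12}$, which says that the graph $\Gamma := \{(h,\xi_h) : h \in \mathcal H\}$ has at least $\tau^{12}|G|^3$ additive quadruples. By the Balog--Szemer\'edi--Gowers theorem \cite{gow,tv}, it has a subset of size at least $\tau^{O(1)}|G|$ and doubling at most $\tau^{-O(1)}$. Hence some coset of a subspace $U \leq G\times\widehat G$, with $|U| \leq |G|/\kappa_1$, contains at least $\kappa_1|G|$ points of $\Gamma$.

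The projection of $U$ to $G$ has size at least $\kappa_1|G|$, so its kernel has size at most $\kappa_1^{-2}$. The coset is thus covered by $\kappa_1^{-2}$ graphs of affine maps. One of these, say $h \mapsto Mh+\zeta$, agrees with $\xi_h$ at $\kappa_1^3|G|$ points or more.

Write $M = B+M'$ with $B$ self-adjoint and $M'$ skew-adjoint. If $P(x) := \frac12Bx\cdot x$ then $Bh\cdot x = P(x+h)-P(x)-P(h)$. So there are functions $g_1,g_2$, bounded by $1$, with
\[ \kappa_2 := \tau\kappa_1^3 \leq \E_h|\E_xg_1(x)g_2(x+h)e(-M'h\cdot x)|. \]
Apply Cauchy--Schwarz, expand the square with variables $x,x'$, and substitute $h = y-x-x'$. For some $y$ we obtain functions $a,a'$, bounded by $1$, with
\[ \kappa_2^2 \leq |\E_{x,x'}a(x)a'(x')e(2M'x'\cdot x)| \leq p^{-\operatorname{rank}(M')/2}. \]
Thus $M'$ takes at most $\kappa_2^{-4}$ values. Restrict to the most popular value among our points, and absorb it into $\zeta$.
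\end{proof}

\section{Proof of the density increment}\label{final-sec}

We can now prove Theorem \ref{inc}. Here $o(1)$ denotes a quantity which tends to zero as $L\to\infty$, uniformly in everything else.

Take $r$ and $c_0$ from Proposition \ref{counting}, and put $c_1 := c_0/10$ and $c := c_1/8$. Let $d \lesssim L^5$ bound the number of linear forms in Corollary \ref{grid}, applied with $\eps = c_0/2$ and with $2L$ in place of $L$. For large absolute constants $C_1$ and then $C_2$, put
\begin{gather*}
\tau := e^{-C_1L^2}, \qquad \eta := \tfrac13e^{-2Lr^2}, \qquad D_0 := \lceil2Ld/c\rceil \lesssim L^6,\\
m := \lceil C_2(D_0+dL^2+L^3)\rceil \lesssim L^7.
\end{gather*}
In Step 3 we shall meet a quantity $\rho \lesssim L^{11}$ which depends only on $p$ and these parameters. We take
\[ R := 200(m+1)(D_0+1) + \lceil L^2\rho\rceil \lesssim L^{13}. \]

By Lemma \ref{rank} with $\V_1=\V_2=\V$ and $\Psi(x,y) = 1_A(x)$, we may assume that $\V = \{x\in W : Q(x)=0\}$ has rank at least $R$. This does not decrease $\alpha$, and does not increase $D$ or the cost. Replace $A$ by $A\cap\V$, and put $f := 1_A/\alpha \leq e^L/2$. If $\Lambda_W(f) \geq p^{-3D}/20$ then the first alternative holds, because $\Lambda_G(1_A) \geq p^{-2\codim W}\Lambda_W(1_A)$. So suppose that $\Lambda_W(f) < p^{-3D}/20$.

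\medskip\noindent\textit{Step 1: many grids on a random frame.}
Let $\phi' = (x;h_1,\dots,h_m,h)$ be a random $(m+1)$-frame of $\V$, and put $\phi := (x;h_1,\dots,h_m)$. By Lemma \ref{frames}(iii) and affine invariance, $\E_{\phi'}\Lambda(f\circ\phi') \leq 1/20+o(1)$. Using Lemma \ref{frames}(i) as well, we see that with probability at least $1/2$ we have $\Lambda(f\circ\phi') \leq 1/4$ and $\E(f\circ\phi') = 1+o(1)$. For these $\phi'$, apply Proposition \ref{counting} to $f\circ\phi'$ divided by its mean. This gives
\[ \E_{\phi'}\E_{z\in F^{m+1}}\square_r\big(\Delta_z(f\circ\phi')\big) \geq 3(1+c_0/2)^{r^2}. \]
The quantity $\E_{\phi'}\prod_{i,j}\Delta_z(f\circ\phi')(x_i+y_j)$ takes the same value for all linearly independent tuples $x_1,\dots,x_r,y_1,\dots,y_r,z$ in $F^{m+1}$. We may therefore fix $z$ to be the last basis vector and take $x_i,y_j \in F^m$, with an error of $O(p^{2r+1-m}e^{2Lr^2}) = o(1)$. Since the grid count never exceeds $e^{2Lr^2}$, it follows that with probability at least $3\eta$
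\begin{equation}\label{manygrids} \square_r\big((\Delta_hf)\circ\phi\big) \geq (1+c_0/2)^{r^2}. \end{equation}

\medskip\noindent\textit{Step 2: linear increments for the derivatives.}
When \eqref{manygrids} holds, Corollary \ref{grid} gives an affine subspace of $F^m$ on which $(\Delta_hf)\circ\phi$ has average at least $1+c_0/8$. If $C_1$ is large, this subspace is cut out by at most $d$ elements of $\Spec_\tau((\Delta_h1_A)\circ\phi)$.

Condition on $h$, and put $W_h := \{x \in W : \nabla Q(x)\cdot h = 0\}$. This has codimension exactly $D$ in $W$, and $\Delta_h1_{\V} = 1_{\V\cap W_h}$ because $\nabla^2Q\,h\cdot h = 0$. From the definition of a frame, $\phi$ is now a uniformly random $m$-frame of the variety $\V\cap W_h$ in $W_h$, which has rank at least $R-2D$. Apply Proposition \ref{lift} to $\Delta_h1_A$ on $W_h$. We conclude that, with probability at least $2\eta$, the vector $h$ admits an affine subspace $H_h \subseteq W_h$ with
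\[ p^D\E_{H_h}\Delta_hf \geq 1+c_0/8-o(1). \]
Call such $h$ \emph{good}. By Lemma \ref{frames}(iii), the good $h$ have density at least $\eta p^{-3D}$ in $\dot W$.

The subspace $H_h$ is cut out of $W_h$ by at most $d$ linear forms from the spectrum specified in Proposition \ref{lift}. Extend these forms to $\dot W$. Since $\Delta_h1_A$ is supported on $W_h$, the extensions lie in $\Spec_{\tau'}(\Delta_h1_A)$, computed on $W$, where $\tau' := \frac12\tau\eta p^{-3D}$. They cut out an affine subspace $H_h^+ \subseteq W$ with $H_h^+\cap W_h = H_h$. Also $p^D\E_{H_h}1_{\V} = 1+o(1)$ by \eqref{gauss}. So every good $h$ satisfies
\begin{equation}\label{goodh} \E_{x\in W}\big(\Delta_hf(x) - (1+c_1)\Delta_h1_{\V}(x)\big)1_{H_h^+}(x) \gg p^{-2D-d}. \end{equation}

\medskip\noindent\textit{Step 3: the new quadratics.}
Choose an origin in $W$, and apply Lemma \ref{list} to $1_A$ with parameter $\tau'$. The list has length $K$ with $\log K \lesssim L^6$, and it accounts for at least half of the good $h$. By the pigeonhole principle there are $k \leq d$ members $(B_i,\zeta_i)$ of the list, a set $\mathcal H$ of good $h$ of density at least $\frac12\eta p^{-3D}(K+1)^{-d}$, and a map $\gamma : \mathcal H \to F^k$, such that
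\[ H_h^+ = \{x : (B_ih+\zeta_i)\cdot x = \gamma_i(h) \text{ for } 1 \leq i \leq k\} \qquad (h\in\mathcal H). \]
Put $P_i(x) := \frac12B_ix\cdot x$ and $P_i'(x) := P_i(x)-\zeta_i\cdot x$. Then $x \in H_h^+$ if and only if $P(x+h)-P'(x) = \gamma'(h)$, where $\gamma' := \gamma+P$. Define a function on $\V\times\V$ by
\[ \Psi(x,y) := \big(f(x)f(y)-1-c_1\big)\,1_{y-x\in\mathcal H}\,1_{P(y)-P'(x)=\gamma'(y-x)}. \]
Summing \eqref{goodh} over $\mathcal H$ gives $\E_{\V\times\V}\Psi \geq e^{-\rho}$, where $\rho \lesssim dL^6 \lesssim L^{11}$ can be chosen independently of $A$, $\V$ and $R$. We may suppose that $\rho \geq L_1$, where $L_1 := L+2D_0\log p \lesssim L^6$.

Partition $\V\times\V$ according to the values of $P'(x)$ and $P(y)$. Each part is a product of parallel varieties with $D+k$ equations. Choose a part on which the average of $\Psi$ is largest, and apply Lemma \ref{rank}. We obtain parallel varieties $\V_1,\V_2 \subseteq \V$ of rank at least $R$, with at most $D+d$ equations, such that $\E_{\V_1\times\V_2}\Psi \geq e^{-\rho}$ and
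\begin{equation}\label{costs} \cost_R(\V_i) - \cost_R(\V) \leq (R+1)d \lesssim L^{18}. \end{equation}
On $\V_1\times\V_2$ the two indicators in $\Psi$ depend only on $y-x$.

\medskip\noindent\textit{Step 4: the increment.}
By choosing origins, identify the two ambient affine spaces with a single vector space $U$. The product of the two indicators becomes $1_S(y-x)$ for some $S \subseteq U$. Let $\nu_i$ be the weight of $\V_i$, and put $g_i := f\nu_i \leq e^{L_1}$. By \eqref{gauss} and the choice of $R$,
\begin{equation}\label{unif} \E\nu_iw = \E w + o(1) \quad\text{whenever}\quad \log\|\widehat w\|_1 \leq O(L\rho). \end{equation}
Step 3 shows that
\[ \E_{x,y\in U}\big(g_1(x)g_2(y) - (1+c_1)\nu_1(x)\nu_2(y)\big)1_S(y-x) \geq e^{-\rho}/2. \]
In particular the distribution $b := 1_S/\E1_S$ is at most $e^{4\rho}$. Put $\Phi(x) := \E_yg_2(x+y)b(y)$, so that $\|\widehat\Phi\|_1 \leq \|g_2\|_2\|b\|_2 \leq e^{3\rho}$. The same bound holds with $\nu_2$ in place of $g_2$, so \eqref{unif} gives $\E_{x,y}\nu_1(x)\nu_2(y)b(y-x) = 1+o(1)$. Therefore
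\[ \E g_1\Phi \geq 1+c_1-o(1). \]

If $\E g_1 \geq 1+c_1/3$, then $\V' := \V_1$ gives the second alternative. Otherwise, H\"older's inequality and the bound $g_1 \leq e^L\nu_1$ show that for every positive integer $s$
\[ \E\nu_1\Phi^s \geq e^{-L}(1+c_1/2)^s. \]
Take $s := \lceil C_3L\rceil$ with $C_3$ a large absolute constant. Since $\|\widehat{\Phi^s}\|_1 \leq e^{3s\rho}$, we can remove $\nu_1$ by \eqref{unif}, and we find that $\|\Phi\|_s \geq 1+c_1/3$.

Now apply Lemma \ref{sift} to $g_2$ and $b$. It gives a subspace $V \leq U$ with
\[ \codim V \lesssim s^2L_1\rho \lesssim L^{2+6+11} = L^{19}, \]
and a $V$-invariant distribution $w$ with $\E g_2w \geq 1+c_1/6$ and $\log\|\widehat w\|_1 \ll L\rho$. By \eqref{unif}, $\E\nu_2w = 1+o(1)$. Hence $\E(g_2-(1+c)\nu_2)w > 0$, and so some coset $H$ of $V$ has $\E_Hg_2 > (1+c)\E_H\nu_2$.

Thus $\V' := \V_2\cap H$ is non-empty, and $A$ has density at least $(1+c)\alpha$ in it. It is a variety with at most $D+d$ equations, and by \eqref{costs} we have $\cost_R(\V') - \cost_R(\V) \lesssim L^{19}$. This proves Theorem \ref{inc}. \qed

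\end{document}
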